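\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{qu}[tm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[tm]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Nklt}{Nklt}

\title{Asymptotically optimal generation of jets\\ for adjoint vector bundles}
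\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension
$n\ge2$, and let $E$ be an $N$-nef vector bundle in the sense of de Cataldo.
We prove that $K_X^{\otimes2}\otimes E\otimes L^{\otimes m}$ generates
simultaneous jets of orders $s_1,\dots,s_p$ as soon as
$m\ge 2\sum(s_i/2n+25)^n$. At one point this is optimal except for the
constant $25$, already for trivial $E$. A second bound covers jets of low order,
and both extend to higher powers of $K_X$. We also prove that
$K_X^{\otimes2}\otimes L^{\otimes m}$ is very ample for
$m\ge 15n^2/\log n+5n$, and that
$K_X^{\otimes2}\otimes\E(h)\otimes L^{\otimes m}$ is globally generated for
$m\ge28n^2$, for every semi-positive singular hermitian metric $h$ on a vector
bundle.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

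\section{Introduction}

This paper determines the asymptotic size of the twist needed for an adjoint
vector bundle to generate jets of a given order. Let $X$ be a complex projective
manifold of dimension $n\ge2$, $L$ an ample line bundle and $E$ a suitably
semi-positive vector bundle. The bundles in question are
$$
\mathfrak P=K_X^{\otimes a}\otimes E\otimes L^{\otimes m}.
$$

Suppose first that $E$ is trivial. For freeness one can take $a=1$. Angehrn and
Siu \cite{AS} gave a bound quadratic in $n$, Han \cite{Han} gave a linear one,
and Fujita's bound $m\ge n+1$ is obtained in the recent preprint \cite{OAI}.
Much less is known about tangent vectors and higher jets, where the general
results require $a\ge2$. For $a=2$ they begin with Demailly \cite{D93} and Siu
\cite{Siu}. The best published bound known to us is that of \cite{D96}:
simultaneous jets of orders $s_1,\dots,s_p$ are generated when
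\begin{equation}\label{dem}
m\ge 2+\sum_{i=1}^p\binom{3n+2s_i-1}{n}.
\end{equation}
This is exponential in $n$, even for very ampleness. Polynomial bounds are
available if $a$ is allowed to grow with $n$ and the $s_i$; see \cite{Mur}.

De Cataldo \cite{dC} developed singular hermitian metrics (s.h.m.) on vector
bundles in order to carry such results over to higher rank. His effective theorem
\cite[Theorem 5.2.2]{dC} asserts, among other things, that for $a=2$ and $E$
$N$-nef the bundle $\mathfrak P$ generates these jets when
$m\ge 2n\sum\binom{3n+2s_i-3}{n}+2pn+1$.

\begin{qu}\label{question}
What is the smallest value of $m$ that works for all $X$, $L$ and $E$? Is there
an effective statement when $E$ carries only a singular semi-positive metric?
\end{qu}

Here are the answers obtained for $a=2$. Theorem \ref{main} and Proposition
\ref{sharp} treat every $a\ge2$.

\medskip\noindent
{\bf Effective generation of jets.}
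{\em Let $E$ be $N$-nef. Then $K_X^{\otimes2}\otimes E\otimes L^{\otimes m}$
generates simultaneous jets of orders $s_1,\dots,s_p$ at arbitrary distinct
points if
$$
m\ge 2\sum_{i=1}^p\Big(\frac{s_i}{2n}+25\Big)^n
\qquad\text{or}\qquad
m\ge 20n\max\Big\{n,\ \sum_{i=1}^p\Big(\frac{s_i}{2n}+1\Big)^n\Big\}.
$$
It separates pairs of points and generates $1$-jets if $m\ge15n^2/\log n+5n$.
Conversely, for every $n$ and every $s\ge6n$ there is a pair $(X,L)$ for which
$K_X^{\otimes2}\otimes L^{\otimes m}$ fails to generate $s$-jets at some point
whenever $m<2\big(\frac{s}{2n}-2\big)^n$.}
\medskip

Thus the optimal bound for $s$-jets at one point is asymptotic to $2(s/2n)^n$ as
$s\to\infty$. In this limit (\ref{dem}) is too large by the factor
$(4n)^n/(2\cdot n!)$. For very ampleness our bound is smaller than (\ref{dem})
from $n=4$ on. As to the second question, if $h$ is any s.h.m.\ with
$\Theta_h(E)\ge^\mu_N0$, then
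$K_X^{\otimes2}\otimes\E(h)\otimes L^{\otimes m}$ is generated for $m\ge28n^2$,
also at the poles of $h$. We do not reach a bound linear in $n$ for very
ampleness, and we prove nothing for $a=1$.

\medskip
As in \cite{dC}, the task is to construct singular metrics on line bundles. We
count the linear conditions that a divisor must satisfy in order to be non-klt
along a subvariety. If curves always impose more conditions than the prescribed
multiplicities do, then the general divisor with these multiplicities has
isolated non-klt points. The count is done by descending induction on the
dimension. Suppose a subvariety $Z$ imposed too few conditions. Then there would
be divisors that are very singular along $Z$ and klt along larger subvarieties.
By adjunction they give sections that cut out $Z$ with high multiplicity, and
these force $Z$ to impose many conditions after all. A separate count for curves
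yields the optimal constant.

Several ingredients come from earlier work. Using sections of one adjoint bundle
to build a metric for the next is the idea of \cite{D93,Siu}. Our exponentially
weighted count is an asymptotic form of the functional minimized in \cite{OAI};
a similar one occurs in \cite{HL}. No result of these two papers is used. Lemma
\ref{weighted} is in the spirit of the successive minima of Ambro--Ito \cite{AI}
and the partial jets of Fulger--Lozovanu \cite{FL}. The examples are a variant of
Miranda's \cite[\S5.2]{Laz}; that jets cannot be generated by a twist linear in
$s$ was observed, for $a=1$, in \cite[Remark 1.7]{EKL}.

\medskip
In \S{\bf1} we set up the notation and state the results we quote. \S{\bf2}
estimates the number of conditions imposed by a valuation. \S{\bf3} constructs
divisors with small non-klt locus: the induction is in \S3.2 and the count for
curves in \S3.3. \S{\bf4} contains the metrics, the main theorem and the examples.

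\section{Notation and preliminaries}

\subsection{Divisors and valuations}

Our references are \cite{Laz} and \cite{KM}. Throughout, $X$, $n$ and $L$ are as
in the Introduction, and $e$ is the base of natural logarithms. Divisors have
rational coefficients, $\sim$ is $\Q$-linear equivalence, and line bundles are
often written additively. For $D\ge0$, $\Nklt(D)$ is the zero set of the
multiplier ideal $\J(D)$. We put
$$
H=K_X+\tfrac52nL,
$$
which is ample by the cone theorem.

\medskip\noindent{\bf Valuations.}
A {\em valuation} is $v=\theta\ord_G$, with $\theta>0$ real and $G$ a prime
divisor over $X$. Its log discrepancy is $A(v)=\theta A(G)$, and its center is
the image of $G$ in $X$. An {\em order function} is the minimum of finitely many
valuations. For an order function $v$ and $\gamma\in\R$, $\fa_\gamma(v)$ is the
ideal sheaf $\{v\ge\gamma\}$.

\medskip\noindent{\bf Systems.}
A {\em system} of a divisor $Q$ is a non-zero subspace $V\subseteq H^0(X,kQ)$,
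for some $k>0$ with $kQ$ integral. If $\fb$ is its base ideal, we write
$v(V)=v(\fb)/k$. Replacing $V$ by a power changes neither $v(V)$ nor the base
locus $\Bs V$. For rational $\lambda>0$, a system of $Q$ gives one of $\lambda Q$,
with all orders multiplied by $\lambda$. If $k\ge2$ and $kD'$ is a general
member of $V$, then $\J(D')=\J(\fb^{1/k})$, and
$\Nklt(D+D')\subseteq\Nklt(D)\cup\Bs V$ for any given $D\ge0$
\cite[\S9.2]{Laz}.

\medskip\noindent{\bf Two facts on ideals.}
Let $\fb_\bullet$ be a non-zero graded sequence of ideals and $\nu$ a positive
integer. The ideal $\fj_\nu=\J(\fb_k^{\nu/k})$ is the same for all large and
divisible $k$. For such $k$, all $i\ge1$ and all valuations $u$, subadditivity
and the definition of multiplier ideals give (\cite{ELS}, \cite[Chapter 11]{Laz})
\begin{equation}\label{els}
\fb_{i\nu}\subseteq\fj_\nu^{\,i},\qquad
u(\fj_\nu)\ge\frac\nu k\,u(\fb_k)-A(u).
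\end{equation}
If $\fa$ is primary to a smooth point of a variety of dimension $c$, its Samuel
multiplicity satisfies \cite{dFEM}
\begin{equation}\label{dfem}
\mult(\fa)\ge\big(c/\lct(\fa)\big)^c .
\end{equation}

\subsection{Singular hermitian metrics}

We recall the language of \cite{dC}. Let $\omega$ be a K\"ahler form and
$N=\min(n,\operatorname{rank}E)$. Inequalities on tensors of rank at most $N$ are
inequalities in the sense of Nakano. The bundle $E$ is {\em $N$-nef} if for every
$\epsilon>0$ it has a hermitian metric with curvature
$\ge-\epsilon\omega\otimes\mathrm{Id}$. Nef line bundles and Nakano semi-positive
bundles are examples.

An s.h.m.\ $h$ is a measurable metric which, off a closed null set, is the
$\mathcal C^2$-limit of hermitian metrics $h_j$. The notation
$\Theta_h(E)\ge^\mu_N\theta$ means that the $h_j$ increase and
$\Theta_{h_j}(E)\ge\theta_j-\chi_j\,\omega\otimes\mathrm{Id}$. Here the
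$\theta_j\ge\theta\otimes\mathrm{Id}$ are continuous and tend to $\Theta_h(E)$
a.e., and the $\chi_j\ge0$ are continuous, tend to $0$ a.e.\ and are bounded by
one continuous function. The sheaf $\E(h)$ consists of the locally
square-integrable holomorphic sections of $E$. For a line bundle it is
$E\otimes\mathcal I(h)$.

\begin{tm}[{\cite[2.4.5, 2.4.7, 4.1.2, 4.1.3, 4.2.3]{dC}}]\label{van}
Let $(Y,\omega)$ be a weakly pseudoconvex K\"ahler manifold. Let $(B,h_B)$ be a
line bundle with a singular metric, smooth off a proper analytic subset, whose
curvature current is $\ge\epsilon\omega$ for some $\epsilon>0$.
\begin{enumerate}
\item[\rm(1)] If $Y$ is compact and $E$ is $N$-nef, then
$H^q(Y,K_Y\otimes E\otimes B\otimes\mathcal I(h_B))=0$ for $q>0$.
\item[\rm(2)] If $\Theta_h(E)\ge^\mu_N0$, then $\E(h)$ and $\E(h\otimes h_B)$ are
coherent, and $H^q(Y,K_Y\otimes\E(h\otimes h_B))=0$ for $q>0$.
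\end{enumerate}
\end{tm}

\section{Linear systems and valuations}

\subsection{Adjunction}

The minimal model program turns a singular divisor into a system with small base
locus.

\begin{lm}\label{adj}
For every divisor $D\ge0$ there is a system $V$ of $H+D$ such that
$\Bs V\subseteq\Nklt(D)$ and $v(V)\ge v(D)-A(v)$ for all valuations $v$.
\end{lm}

\begin{proof}
On a log resolution $Y_0$ write the pull-back of $K_X+D$ as
$K_{Y_0}+\sum d_iG_i$. Let $\Delta_0$ be the sum of the terms with $0\le d_i<1$.
By \cite[Theorem 1.2]{BCHM}, the klt pair $(Y_0,\Delta_0)$ has a $\Q$-factorial
minimal model $\pi:(Y,\Delta)\to X$ over $X$. Write
$$
K_Y+\Delta=\pi^*(K_X+D)-F.
$$
Then $-F$ is $\pi$-nef and $\pi_*F\ge0$, so $F\ge0$ by the negativity lemma
\cite[3.39]{KM}. The components of $F$ come from divisors $G_i$ with $d_i\ge1$,
so they lie over $\Nklt(D)$. Since $(Y,\Delta)$ is klt, $A(v)-v(D)+v(F)>0$ for
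all $v$.

By the cone theorem \cite[3.7]{KM}, every $(K_Y+\Delta)$-negative extremal ray is
spanned by a curve on which $K_Y+\Delta$ has degree at least $-2n$. This curve is
not contracted by $\pi$, so $\pi^*L$ has degree at least $1$ on it. Hence
$K_Y+\Delta+2n\pi^*L$ is nef. By the base point free theorem \cite[3.3]{KM},
$$
K_Y+\Delta+\tfrac52n\,\pi^*L=\pi^*(H+D)-F
$$
is semiample. A free multiple gives a system whose base ideal pulls back to
$\OO_Y(-kF)$.
\end{proof}

\subsection{Weighted jets}

\begin{lm}\label{weighted}
Let $B$ be an ample line bundle on a projective manifold $Y$ of dimension
$c\ge1$, $\fa$ an ideal with finite zero set $\Sigma$, and
$1\le l_1\le\dots\le l_c$ integers. Assume that for each $j$ some subspace of
$H^0(Y,B)$ has base ideal contained in $\fa^{l_j+1}$ and base locus $Z_j$ of
dimension $<j$.

Then at each $y\in\Sigma$ the ideal $\fa_y$ has a reduction $(g_1,\dots,g_c)$
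with the following property. Let $\fc$ be the ideal equal to
$(g_1^{l_1},\dots,g_c^{l_c})$ at the points of $\Sigma$ and trivial elsewhere.
For $i\gg0$ we have $H^1(Y,\fc^i\otimes B^{\otimes i})=0$, and the base ideal of
$H^0(Y,\fc^i\otimes B^{\otimes i})$ has the same integral closure as $\fc^i$.
\end{lm}

\begin{proof}
Put $Z_{c+1}=Y$. Take for the $g_j$ general linear combinations of generators of
$\fa_y$. As $\dim Z_{j+1}\le j$, the elements $g_1,\dots,g_j$ generate a
reduction of $\fa$ in $\OO_{Z_{j+1},y}$ for every $j$ \cite[\S8.6]{HS}.

Let $C$ be an integral curve, and let $j\ge1$ be least with $C\subseteq Z_{j+1}$.
Then $C\not\subseteq Z_j$. At every point $z$ of the normalization of $C$ over
$\Sigma$ we have $\ord_z\fa=\ord_zg_{j'}$ for some $j'\le j$, and hence
$l_j\ord_z\fa\ge\ord_z\fc$. Therefore
$$
B\cdot C\ \ge\ (l_j+1)\sum_z\ord_z\fa\ \ge\ (1+1/l_c)\sum_z\ord_z\fc .
$$
Let $\pi$ be the blow-up of $\fc$, with exceptional Cartier divisor $G$. Since
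$-G$ is $\pi$-ample, the inequality shows that $\pi^*B-(1+1/l_c)G$ is nef. Also
$\pi^*B-\eta G$ is ample for small $\eta>0$. So $\pi^*B-G$ is ample. For $i\gg0$
we have $R\pi_*\OO(-iG)=\fc^i$ \cite[5.4.24]{Laz}, and both assertions follow.
\end{proof}

\subsection{The conditions imposed by a valuation}

Fix $q$ such that $qL$ is very ample. Let $\Pi_1,\dots,\Pi_n\in|qL|$ be very
general, chosen after all the other data. Put $X_0=X$ and
$X_i=\Pi_1\cap\dots\cap\Pi_i$. For a line bundle $B$ and an ideal $\fd$ set
$$
\rho_i(B,\fd)=\operatorname{rank}\big(H^0(X,B)\to
H^0(B\otimes\OO_{X_i}/\fd\OO_{X_i})\big).
$$
For a given order function $v$ there are only countably many ideals
$\fd=\fa_\gamma(v)$. So the equation of $\Pi_{i+1}$ is a non-zero-divisor on each
$\OO_{X_i}/\fd\OO_{X_i}$. Multiplication by it shows that
\begin{equation}\label{restr}
\rho_i(B+qL,\fd)\ge\rho_i(B,\fd)+\rho_{i+1}(B+qL,\fd)\qquad(0\le i<n).
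\end{equation}
Since $\rho_i\ge\rho_{i+1}$, iteration gives
\begin{equation}\label{tang}
\rho_0(B+rqL,\fd)\ge\binom{r+d}{d}\rho_d(B,\fd)\qquad(d<n,\ r\ge0).
\end{equation}

\begin{lm}\label{slice}
Let $v$ be a valuation whose center $Z$ has dimension $d\ge1$, and put $c=n-d$.
Let $R$ be ample and $0<\epsilon_1\le\dots\le\epsilon_c$. Assume that $R$ has
systems $V_1,\dots,V_c$ with $v(V_j)\ge\epsilon_j$ and $\dim\Bs V_j<d+j$. Then
for every $\gamma>0$
$$
\liminf_k\frac{\rho_d(kR,\fa_{k\gamma}(v))}{k^c}\ \ge\
q^d\Big(\frac c{A(v)}\Big)^c
\vol\Big\{\alpha\in\R_{\ge0}^c:\ \sum\alpha_j\le\gamma,\
\sum\frac{\alpha_j}{\epsilon_j}\le1\Big\},
$$
where $kR$ runs through the multiples of a fixed very ample multiple of $R$.
\end{lm}

\begin{proof}
The numerator is non-decreasing in $k$, so we may restrict $k$ to the multiples
of any fixed integer. Put $A=A(v)$ and $Y=X_d$. Fix an integer $\nu>A$, let
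$\fj_\nu$ be attached to the sequence $\fa_\bullet(v)$, and put
$\fa=\fj_\nu\OO_Y$. By (\ref{els}), $\fa_{i\nu}(v)\subseteq\fj_\nu^{\,i}$ and
$v(\fj_\nu)\ge\nu-A$. So the zero set of $\fa$ is $\Sigma=Z\cap Y$, which has at
least $q^d$ points. Log canonical thresholds do not increase under restriction to
$Y$. Thus $\lct_y(\fa)\le A/(\nu-A)$ for $y\in\Sigma$, and (\ref{dfem}) gives
$$
\mult(\fa_y)\ge\big(c(\nu-A)/A\big)^c .
$$

Choose positive rationals $\epsilon'_1\le\dots\le\epsilon'_c$ with
$\epsilon'_j<\epsilon_j$. Passing to powers, assume that
$V_j\subseteq H^0(k_0R)$, that the $l_j=k_0\epsilon'_j/\nu$ are integers, and
that $k_0\epsilon_j\ge\nu(l_j+1)$. Then Lemma \ref{weighted} applies to the
restrictions of the $V_j$ to $Y$. For $k=ik_0\gg0$ the sections of $kR$ on $X$
surject onto those on $Y$, and hence onto $\OO_Y/\fc^i$. Consequently
$\rho_d(kR,\fa_{k\gamma}(v))$ is at least the colength of
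$\fc^i+\fa^{\lfloor k\gamma/\nu\rfloor}$.

There is $l_0$ with $\fa_y^{l+l_0}\subseteq(g_1,\dots,g_c)^l$ for all $l$. So at
$y$ the ideal $\fc^i+\fa^{\lfloor k\gamma/\nu\rfloor}$ lies in the ideal
generated by the monomials $g^\alpha$ with
$$
\sum\alpha_j/\epsilon'_j\ge k/\nu\qquad\text{or}\qquad
\sum\alpha_j\ge\lfloor k\gamma/\nu\rfloor-l_0 .
$$
The ring $\widehat\OO_{Y,y}$ is free of rank $\mult(\fa_y)$ over
$\mathbb C[[g_1,\dots,g_c]]$. Hence the colength of this last ideal is
$\mult(\fa_y)$ times the number of remaining monomials. That number is asymptotic
to $(k/\nu)^c$ times the volume in the statement, with $\epsilon'_j$ in place of
$\epsilon_j$. Sum over $\Sigma$, and let $\epsilon'_j\to\epsilon_j$ and
$\nu\to\infty$.
\end{proof}

For an ample divisor $Q$ and an order function $v$ define
$$
\delta_Q(v,\gamma)=\lim_k\frac{\rho_0(kQ,\fa_{k\gamma}(v))}{k^n},\qquad
W_Q(v)=\int_{\R}\delta_Q(v,\gamma)\,e^{-\gamma}\,d\gamma .
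$$
The limit is over the $k$ with $kQ$ integral. It exists because, up to the factor
$n!$, it is the difference of two volumes on a birational model. It vanishes for
$\gamma\le0$ and is non-decreasing in $\gamma$. Neither $\delta_Q$ nor $W_Q$
decreases when an ample divisor is added to $Q$. Counting Taylor coefficients at
distinct points $x_i$, we find, for $\kappa_i>0$,
\begin{equation}\label{points}
W_Q\big(\min_i\ \kappa_i^{-1}\ord_{x_i}\big)\le\sum_i\kappa_i^n .
\end{equation}

\begin{cor}\label{count}
In Lemma \ref{slice} suppose that $\epsilon_j=j\ell$ for some $\ell>0$. Then for
every rational $t>0$
$$
e^{A(v)}W_{R+tL}(v)\ \ge\ \frac{t^d}{d!}\,e^{c}\,(1-e^{-\ell})^c .
$$
\end{cor}

\begin{proof}
Apply (\ref{tang}) with $r=kt/q$, then Lemma \ref{slice}, and integrate in
$\gamma$. This gives
$$
W_{R+tL}(v)\ge\frac{t^d}{d!}\Big(\frac c{A(v)}\Big)^c
\int_{\alpha\ge0,\ \sum\alpha_j/j\le\ell}e^{-\sum\alpha_j}\,d\alpha .
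$$
Substitute $y_i=\sum_{j\ge i}\alpha_j/j$. Then $\sum y_i=\sum\alpha_j$ and
$d\alpha=c!\,dy$, and the domain becomes $\ell\ge y_1\ge\dots\ge y_c\ge0$. By
symmetry the integral is $(1-e^{-\ell})^c$. Finally, $e^A(c/A)^c\ge e^c$ for all
$A>0$.
\end{proof}

\section{Divisors with small non-klt locus}

\subsection{A criterion}

Given an order function $v$, a valuation $u$ and an ample divisor $Q$, put
$$
f_u(Q,\gamma)=\inf\{u(D):\ 0\le D\sim Q,\ v(D)\ge\gamma\}\in[0,\infty].
$$
Taking convex combinations of divisors shows that $f_u$ is convex in $Q$ and in
$\gamma$. It is non-decreasing in $\gamma$ and zero for $\gamma\le0$. The next
lemma is a form of the valuative description of asymptotic thresholds; compare
\cite{JM}.

\begin{lm}\label{detect}
Assume that there are divisors $0\le D\sim Q$ with $v(D)\ge\gamma$, and that all
of them satisfy $\dim\Nklt(D)\ge d$. Then for every $\eta>0$ there is a valuation
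$u$ with center of dimension $\ge d$ such that $f_u(Q,\gamma)\ge(1-\eta)A(u)$.
\end{lm}

\begin{proof}
Let $\fb_k$ be the base ideal of $H^0(\fa_{k\gamma}(v)\otimes kQ)$, with
$\fb_k=0$ if $kQ$ is not integral. Fix $\nu>1/\eta$ and then a large and
divisible $k$. The assumption, applied to a general member, gives $u$ with center
of dimension $\ge d$ and $u(\fb_k)\ge kA(u)$. By (\ref{els}),
$u(\fb_{i\nu})\ge i\,u(\fj_\nu)\ge i(\nu-1)A(u)$ for all $i$.
\end{proof}

\begin{lm}\label{gap}
Let $Q$ be ample, $1\le d\le n$ and $0<w\le Q^n/n!$. Assume that
$e^{A(u)}W_Q(u)\ge w$ for all valuations $u$ with center of dimension $\ge d$.
Let $v$ be an order function and $\gamma>0$, with $e^\gamma W_Q(v)<w$. Then there
is $0\le D\sim Q$ with $v(D)\ge\gamma$ and $\dim\Nklt(D)<d$.
\end{lm}

\begin{proof}
Choose $\gamma<\gamma_1<\gamma_2$ with $e^{\gamma_2}W_Q(v)<w$. By monotonicity
$\delta_Q(v,\gamma_2)\le e^{\gamma_2}W_Q(v)<Q^n/n!$, so there are divisors
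$0\le D\sim Q$ with $v(D)\ge\gamma_2$.

Suppose the conclusion fails. Take $u$ from Lemma \ref{detect}, with
$1-\eta=\gamma/\gamma_1$, and put $f=f_u(Q,\cdot)$. Convexity and $f(0)=0$ give
$f(\gamma_1)\ge A(u)$. As $f(\gamma_2)<\infty$, the function $f$ has a supporting
line of finite positive slope at $\gamma_1$. Rescale $u$ so that this slope is
$1$. Then $f(\beta)\ge A(u)+\beta-\gamma_1$ for all $\beta\in\R$. In other words,
a section of $kQ$ with $v\ge k\beta$ has $u\ge k(A(u)+\beta-\gamma_1)$. Hence
$$
\delta_Q(u,A(u)+\beta-\gamma_1)\le\delta_Q(v,\beta).
$$
Integration against $e^{-\beta}d\beta$ yields
$e^{A(u)}W_Q(u)\le e^{\gamma_1}W_Q(v)<w$, a contradiction.
\end{proof}

\subsection{Induction on the dimension of the center}\label{param}

Fix an integer $a\ge2$ and a rational number $t>\frac{15}2n$. Set
$$
P=H+tL,\qquad M=\frac{2t}{15n},\qquad T=\frac t{e^2},\qquad
\vartheta=\min\big\{1,\ e\,(1-M^{1-a})^{n-1}\big\}.
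$$
Then $M>1$ and $T>1.01\,nM$. If $M^{a-1}\ge n$, then $\vartheta=1$.

Round the numbers $\log_M\min\{n/d,M^{a-1}\}$ up to multiples of $1/l$, for a
large integer $l$. We obtain rationals
$a-1\ge\lambda_1\ge\dots\ge\lambda_{n-1}>\lambda_n=0$ such that
\begin{equation}\label{lam}
\min\{n/d,\,M^{a-1}\}\le M^{\lambda_d}\le1.01\,n/d,
\qquad\text{and so}\qquad M^{1+\lambda_d}<T/d .
\end{equation}
Put $Q_d=\lambda_dP+tL$, so that $H+Q_d=(1+\lambda_d)P$.

\begin{pr}\label{induction}
Let $1\le d\le n$, let $x_1,\dots,x_p$ be distinct points, and let $\kappa_i>0$
satisfy $\sum\kappa_i^n<\vartheta\,T^d/d!$. Then there is $0\le D\sim Q_d$ with
$\ord_{x_i}D\ge n\kappa_i$ for all $i$ and $\dim\Nklt(D)<d$.
\end{pr}

\begin{proof}
Put $w_d=\vartheta e^nT^d/d!$. Then $w_1\le\dots\le w_n\le t^n/n!\le Q_d^n/n!$.
By (\ref{points}) and Lemma \ref{gap} with $\gamma=n$, it suffices to prove:
$$
(*)_d\qquad e^{A(u)}W_{Q_d}(u)\ge w_d\quad
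\text{for all valuations $u$ with center of dimension }\ge d.
$$
This is vacuous for $d=n$. Let $d<n$ and assume $(*)_{d'}$ for all $d'>d$. Since
$W_{Q_d}\ge W_{Q_{d'}}$, a valuation $u$ violating $(*)_d$ has center of dimension
exactly $d$.

Suppose such a $u$ exists. For $1\le j\le n-d$ put
$\gamma_j=A(u)+j(1+\lambda_{d+j})\log M$. By (\ref{lam}),
$$
e^{\gamma_j}W_{Q_{d+j}}(u)<w_d\Big(\frac T{d+j}\Big)^j\le w_{d+j}.
$$
Lemma \ref{gap} gives $0\le D_j\sim Q_{d+j}$ with $u(D_j)\ge\gamma_j$ and
$\dim\Nklt(D_j)<d+j$. Apply Lemma \ref{adj} to $D_j$ and divide by
$1+\lambda_{d+j}$. We get systems $V_j$ of $P$ with
$$
u(V_j)\ge j\log M,\qquad\dim\Bs V_j<d+j .
$$
Corollary \ref{count}, with $R=\lambda_dP$ and $\ell=\lambda_d\log M$, now gives
$$
e^{A(u)}W_{Q_d}(u)\ge\frac{t^d}{d!}\,e^{n-d}\,(1-M^{-\lambda_d})^{n-d}.
$$
By (\ref{lam}), $M^{-\lambda_d}\le\max\{d/n,M^{1-a}\}$. We have
$(1-d/n)^{n-d}\ge e^{-d}$ and $(1-M^{1-a})^{n-d}\ge\vartheta/e$, so the last
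factor is at least $\vartheta e^{-d}$. The right-hand side is therefore at least
$w_d$, contrary to the choice of $u$.
\end{proof}

\subsection{One-dimensional base loci}

When only curves can obstruct, the constant can be made optimal.

\begin{pr}\label{curves}
Let $x_1,\dots,x_p$ be distinct points and $\kappa_i>0$. Let $R$ be an ample
divisor having a system $V$ with $\ord_{x_i}V\ge n\kappa_i$ and $\dim\Bs V\le1$.
Then for every rational $t>\sum\kappa_i^n$ there is $0\le D\sim R+tL$ with
$\ord_{x_i}D\ge n\kappa_i$ and $\Nklt(D)$ finite.
\end{pr}

\begin{proof}
Suppose not. Put $v=\min_i\kappa_i^{-1}\ord_{x_i}$ and fix $0<\eta<1$. Lemma
\ref{detect} gives a valuation $u$ with positive-dimensional center such that
the convex function $f(\tau)=f_u(R+\tau L,n)$, $\tau\in\Q_{\ge0}$, satisfies
$f(t)\ge(1-\eta)A(u)$. This function is finite and non-increasing, and it
vanishes for $\tau\gg0$. Taking a supporting line at $t$, we find $\sigma>0$ with
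$$
f(\tau)\ge g(\tau):=f(t)\,(1+\sigma-\sigma\tau/t)\qquad(\tau\in\Q_{\ge0}).
$$
In particular $u(V)\ge g(0)>0$, so the center of $u$ is a curve in $\Bs V$.

Take $k$ as in Lemma \ref{slice}, and put $\fd=\fa_{kn}(v)$, $B_j=kR+jqL$ and
$\fd_j=\fa_{kg(jq/k)}(u)$. By the definition of $f$, every section of $B_j$ that
lies in $\fd$ lies in $\fd_j$. So $H^0(B_j)/H^0(\fd\otimes B_j)$ maps to
$H^0(B_j\otimes\OO_{X_1}/\fd_j\OO_{X_1})$, with rank $\rho_1(B_j,\fd_j)$. The
kernel contains the classes of the sections vanishing on $\Pi_1$. As $\Pi_1$
avoids the $x_i$, these classes form a space of dimension $\rho_0(B_{j-1},\fd)$.
Using (\ref{restr}) we obtain
$$
\rho_0(B_j,\fd)-\rho_0(B_{j-1},\fd)\ \ge\ \rho_1(B_j,\fd_j)\ \ge\
\rho_1(kR,\fd_j).
$$
Summing over $j$,
$$
\operatorname{length}(\OO_X/\fd)\ge\sum_{j\ge1}\rho_1(kR,\fd_j).
$$

Divide by $k^n$ and let $k\to\infty$. The left-hand side tends to
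$\frac{n^n}{n!}\sum\kappa_i^n$. The right-hand side is a Riemann sum of mesh
$q/k$. Lemma \ref{slice} applies to $u$ with $d=1$, $V_1=\dots=V_{n-1}=V$ and
$\epsilon_1=\dots=\epsilon_{n-1}=g(0)$. Since $\rho_1(kR,\fa_{k\gamma}(u))$ is
monotone in $\gamma$, Fatou's lemma gives
$$
\frac{n^n}{n!}\sum\kappa_i^n\ \ge\
\Big(\frac{n-1}{A(u)}\Big)^{n-1}\int_0^\infty
\frac{\max(g,0)^{n-1}}{(n-1)!}\,d\tau
\ =\ \frac{(n-1)^{n-1}}{n!}\Big(\frac{f(t)}{A(u)}\Big)^{n-1}
\frac{(1+\sigma)^n}{\sigma}\,t .
$$
The minimum of $(1+\sigma)^n/\sigma$ is $n^n/(n-1)^{n-1}$. Hence
$\sum\kappa_i^n\ge(1-\eta)^{n-1}t$, which is false for small $\eta$.
\end{proof}

\section{Effective results}

\subsection{Special s.h.m.\ on line bundles}

A vector bundle $F$ {\em generates simultaneous jets of orders} $s_1,\dots,s_p$
if $H^0(X,F)\to\bigoplus_iF\otimes\OO_X/\fm_{x_i}^{s_i+1}$ is onto for all
distinct points $x_1,\dots,x_p$. For integers $a\ge2$ and $s_i\ge0$ define
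$$
m_1=a\sum_{i=1}^p\Big(\frac{s_i}{an}+25\Big)^n,\qquad
m_2=10\,an\max\Big\{n^{1/(a-1)},\ \sum_{i=1}^p\Big(\frac{s_i}{an}+1\Big)^n\Big\},
$$
$$
m_3=\frac{15n^2}{\log n}+5n,\qquad m_4=10(a-1)\,n\,(en)^{1/(a-1)} .
$$

\begin{pr}\label{metrics}
Let $B=(a-1)K_X+mL$. In each of the following cases $B$ carries a singular metric
$h_B$ as in Theorem \ref{van}, with the stated property.
\begin{enumerate}
\item[\rm(1)] Assume that $m\ge\min(m_1,m_2)$, or that $a=2$,
$\sum(s_i+1)\le2$ and $m\ge m_3$. Given distinct points $x_1,\dots,x_p$, the
ideal $\mathcal I(h_B)$ has finite zero set and lies in every
$\fm_{x_i}^{s_i+1}$.
\item[\rm(2)] Assume that $m\ge m_4$. Given a point $x$, the metric $h_B$ is
smooth off $x$. In suitable coordinates centered at $x$ it is comparable to
$(\max_j|z_j|^{\epsilon_j})^{-2}$, where the $\epsilon_j$ are positive rationals
with $\sum1/\epsilon_j<1$.
\end{enumerate}
\end{pr}

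\begin{proof}
(1) Use the notation of \S\ref{param} with $t=m/a-\frac52n$, so that
$aP=aK_X+mL$.

\smallskip\noindent
{\sc Claim.} {\em There are a rational $b\in[1,a]$ and $0\le D_1\sim bP-H$ such
that $\Nklt(D_1)$ is finite and $\ord_{x_i}D_1\ge n+bs_i/a$.}

\smallskip
{\em The case $m\ge m_1$.} Put $\kappa_i=s_i/an+24$ and $\kappa=\max\kappa_i$.
Then $t>\sum\kappa_i^n\ge24^n$. So $M\ge n$, $\vartheta=1$ and $\lambda_2<1$. We
have
$$
\sum(\kappa\kappa_i/11)^n<t^2/121<T^2/2 .
$$
Proposition \ref{induction} with $d=2$, followed by Lemma \ref{adj}, gives a
system of $P$ with base locus of dimension $\le1$. Its order at $x_i$ is at least
$\frac n2(\kappa\kappa_i/11-1)\ge n\kappa_i\kappa/23$. Put $\lambda=23/\kappa<1$
and $b=1+\lambda$. Proposition \ref{curves}, with $R=\lambda P$, gives
$D_1\sim\lambda P+tL=bP-H$ with finite non-klt locus. Since $s_i/a\le n\kappa$,
$$
\ord_{x_i}D_1\ge n\kappa_i=n+s_i/a+23n\ge n+bs_i/a .
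$$

{\em The case $m\ge m_2$.} Here $M\ge m_2/(10an)$, so $\vartheta=1$. Put
$b=1+\lambda_1$ and $\kappa_i=1+bs_i/an$. By Bernoulli's inequality and
(\ref{lam}),
$$
\sum\kappa_i^n\le\Big(\sum(1+s_i/an)^n\Big)^b\le M^b<T .
$$
Apply Proposition \ref{induction} with $d=1$.

{\em The case $m\ge m_3$.} Here $M\ge M_0:=n/\log n\ge\max(e,\log n)$. Hence
$$
-(n-1)\log\Big(1-\frac1M\Big)\le\frac{n-1}{M_0-1}
=\log n+\frac{\log n-1}{M_0-1}\le\log(nM).
$$
Thus $\vartheta\ge e/(nM)$ and $\vartheta T>e$. The numbers $\kappa_i=1+s_i/n$
satisfy $\sum\kappa_i^n<e$. Apply Proposition \ref{induction} with $d=1$, and put
$b=1+\lambda_1$. The claim is proved.

\smallskip
By Lemma \ref{adj}, $bP$ has a system with finite base locus and order at least
$bs_i/a$ at $x_i$. Let $D_2$ be a general divisor of the corresponding system of
$(a-b)P$, with $D_2=0$ if $b=a$. Then $D=D_1+D_2$ has finite non-klt locus and
$\ord_{x_i}D\ge n+s_i$, so $\J(D)\subseteq\fm_{x_i}^{s_i+1}$. Moreover
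$B\sim D+\frac52nL$. Take for $h_B$ the product of the singular metric defined by
$D$ and a smooth positive metric on $\frac52nL$.

\medskip
(2) Choose a rational $t$ with $M^{a-1}\ge en$ and $m>(a-1)(t+\frac52n)$. Then
$\vartheta=1$, and $B-R$ is ample for $R=(a-1)P$. For $1\le j\le n$ the number
$\kappa=1+\frac jn(1+\lambda_j)\log M$ satisfies $\kappa^n<(T/j)^j\le T^j/j!$.
Proposition \ref{induction} and Lemma \ref{adj} give systems $V_j$ of $R$ with
$$
\ord_xV_j\ge j(a-1)\log M\ge j(1+\log n),\qquad\dim\Bs V_j<j .
$$
Pick a rational $\ell$ with $\sum_{j\le n}1/j<\ell<1+\log n$, and put
$\epsilon_j=j\ell$. For large and divisible $k$, Lemma \ref{weighted} applies to
$kR$, with $\fa=\fm_x$ and $l_j=k\epsilon_j$. The resulting reduction of $\fm_x$
has colength $1$, so it is a coordinate system $z_1,\dots,z_n$. The sections of
$\fc^i\otimes ikR$ define a semi-positive metric on $R$ with the required pole.
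Multiply it by a smooth positive metric on $B-R$.
\end{proof}

\subsection{Jets and global generation for vector bundles}

\begin{tm}\label{main}
Let $X$ be a projective manifold of dimension $n\ge2$, $L$ an ample line bundle,
$E$ a vector bundle and $a\ge2$ an integer.
\begin{enumerate}
\item[\rm(1)] If $E$ is $N$-nef and $m\ge\min(m_1,m_2)$, then
$K_X^{\otimes a}\otimes E\otimes L^{\otimes m}$ generates simultaneous jets of
orders $s_1,\dots,s_p$.
\item[\rm(2)] If $E$ is $N$-nef and $m\ge m_3$, then
$K_X^{\otimes2}\otimes E\otimes L^{\otimes m}$ separates pairs of points and
generates $1$-jets. In particular $2K_X+mL$ is very ample.
\item[\rm(3)] If $h$ is an s.h.m.\ on $E$ with $\Theta_h(E)\ge^\mu_N0$ and
$m\ge m_4$, then $K_X^{\otimes a}\otimes\E(h)\otimes L^{\otimes m}$ is globally
generated.
\end{enumerate}
\end{tm}

\begin{rmk}
Apply (1) to $a(K_X+mL)$ and let $a\to\infty$. For $m>10n$ we get, at every point
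$x$, the bound on Seshadri constants
$$
\varepsilon(K_X+mL;x)\ \ge\ n\max\big\{m^{1/n}-25,\ (m/10n)^{1/n}-1\big\}.
$$
For $m=k^n$ the examples of \S\ref{examples} have
$\varepsilon(K_X+mL;x)<n(m^{1/n}+1)$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}]
For (1) and (2) take $h_B$ from Proposition \ref{metrics}(1). By Theorem
\ref{van}(1), the sections of $K_X\otimes E\otimes B$ surject onto those of its
restriction to the finite scheme defined by $\mathcal I(h_B)$. That scheme
contains the fat points in question.

For (3) fix $x$ and take $h_B$ from Proposition \ref{metrics}(2). The quotient of
$\E(h)\otimes B$ by $\E(h\otimes h_B)$ is supported at $x$. By Theorem
\ref{van}(2), its sections lift after twisting by $K_X$. Trivialize $B$ and $E$
near $x$. By Nakayama's lemma it is enough to prove
\begin{equation}\label{skoda}
\E(h\otimes h_B)_x\subseteq\fm_x\,\E(h)_x .
\end{equation}
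We adapt the Koszul proof of Skoda's theorem \cite[\S9.6]{Laz}.

Let $f$ be a germ in the left-hand side. Choose an integer $l>0$ such that all
$r_j=l/\epsilon_j$ are integers; then $n\le\sum r_j<l$. Let $U$ be a small ball
around $0\in\mathbb C^n$, with coordinates $y_j$, mapped to $X$ by
$z_j=y_j^{r_j}$. Let $Y$ be the blow-up of $U$ at $0$, with exceptional divisor
$G$. Then $Y$ is K\"ahler and weakly pseudoconvex, and $\OO_Y(-G)$ is positive.
The map $Y\to X$ is generically finite, so pulling back the approximating metrics
shows that the pull-back $h_Y$ of $h$ again has curvature $\ge^\mu_N0$. Put
$\mathcal G=K_Y\otimes\E(h_Y)$. By Theorem \ref{van}(2), the sheaves
$\mathcal G(-iG)$, $i\ge1$, have no higher cohomology.

The sections $y_1,\dots,y_n$ of $\OO_Y(-G)$ have no common zero. Their Koszul
complex is locally split, so it stays exact after tensoring with
$\mathcal G(-iG)$. For $i\ge n+1$ all its terms are then acyclic, and so
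$$
H^0(\mathcal G(-iG))=\sum_jy_j\,H^0(\mathcal G(-(i-1)G)).
$$
It follows that $H^0(\mathcal G(-lG))\subseteq(y)^{l-n}H^0(\mathcal G)$. Since
$l-n>\sum(r_j-1)$, we have $(y)^{l-n}\subseteq(z_1,\dots,z_n)$.

On $U$ the metric $h_B$ is comparable to $|y|^{-2l}$, and $h$ is bounded below by
a continuous metric. So the pull-back of $f\,dz_1\wedge\dots\wedge dz_n$ is a
section of $\mathcal G(-lG)$. It therefore equals $\sum z_j\phi_j$, where the
$\phi_j$ are holomorphic $E$-valued $n$-forms on $U$, square-integrable for $h$
near $0$. After averaging over the Galois group of $y\mapsto z$, the $\phi_j$
descend to forms $f_j\,dz_1\wedge\dots\wedge dz_n$ with $f_j\in\E(h)_x$. Then
$f=\sum z_jf_j$, which proves (\ref{skoda}).
\end{proof}

\subsection{Optimality}\label{examples}

\begin{pr}\label{sharp}
Let $n\ge2$, $a\ge2$ and $s\ge3an$. There are a projective manifold $X$ of
dimension $n$, an ample line bundle $L$ and a point $x$ such that $aK_X+mL$
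generates $s$-jets at $x$ only if $m\ge a\big(\frac s{an}-2\big)^n$.
\end{pr}

\begin{proof}
Put $k=\lfloor s/an\rfloor-1\ge2$. Let $F_1,\dots,F_{n-1}$ be general forms of
degree $k$ in $z_1,\dots,z_n$, and let $F$ be a general form of degree $k+1$ in
the same variables. Consider
$$
C_0=\{F_1=\dots=F_{n-2}=z_0F_{n-1}-F=0\}\subset\mathbb P^n,\qquad
x=(1:0:\dots:0).
$$
Projection from $x$ identifies $C_0\setminus\{x\}$ with an open subset of the
smooth connected curve $\{F_1=\dots=F_{n-2}=0\}\subseteq\mathbb P^{n-1}$. So
$C_0$ is an integral complete intersection curve of degree $r=k^{n-2}(k+1)$. Its
tangent cone at $x$ is $\{F_1=\dots=F_{n-1}=0\}$, so $\mult_xC_0=k^{n-1}$.

Let $X$ be the blow-up of $\mathbb P^n$ at $(k+1)r+1$ smooth points of $C_0$. Let
$G$ be the sum of the exceptional divisors, $\Lambda$ the pull-back of a
hyperplane, and $C$ the strict transform of $C_0$. Put $S=(k+1)\Lambda-G$. The
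ideal of $C_0$ is generated in degrees at most $k+1$, so the base locus of $|S|$
lies in $C$. As $S\cdot C=-1$, the divisor $\Lambda+rS$ is nef. Since
$\Lambda+\eta S$ is ample for small $\eta>0$, the line bundle
$L=\Lambda+(r-1)S$ is ample. We have
$$
L\cdot C=1,\qquad K_X\cdot C=r\big((n-1)k-2\big)+n-1\le(n-1)(k+1)k^{n-1}.
$$
Suppose that $aK_X+mL$ generates $s$-jets at $x$. Then it has a section of order
$s$ at $x$ whose leading form vanishes on no tangent line of $C$. Hence
$(aK_X+mL)\cdot C\ge sk^{n-1}$. Since $s\ge an(k+1)$, we obtain
$$
m\ \ge\ k^{n-1}\big(s-a(n-1)(k+1)\big)\ \ge\ ak^n\ \ge\
a\Big(\frac s{an}-2\Big)^n .
$$
\end{proof}

For fixed $n$ and $a\ge2$, the optimal bound for $s$-jets at one point is
therefore $a(s/an)^n+O(s^{n-1})$, in every rank. For $s=1$ the optimal dependence
on $n$ is not determined here. Projective space shows only that $m\ge2n+3$ is
necessary when $a=2$.

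\begin{qu}
Does Theorem \ref{main}(2) hold with a bound linear in $n$? Does it hold for all
$m\ge2n+3$?
\end{qu}

\end{document}
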